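\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathrm d}
\newcommand{\B}{\mathcal B}
\def\paragraph#1{\subsubsection*{{\bf #1}}}

\begin{document}

\title[Ergodicity of the theta sum cocycle]{Ergodicity of the theta sum cocycle over Heisenberg nilflows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the skew product on $\T^2\times\CC$ which generates the finite theta sums $\sum_{k<n}e^{2\pi i(\theta k^2+kx)}$ is ergodic for every irrational~$\theta$. Hence, for every irrational $\theta$ and almost every $x$, these sums are dense in the complex plane. The earlier results of Forrest, of Fayad and of Greschonig, Nerurkar and Voln\'y concern numbers $\theta$ with very good rational approximations. The proof rests on a rescaling of the sums that resembles the renormalization of orbit segments of Heisenberg nilflows, as developed by Flaminio and Forni and by Cosentino and Flaminio. From this rescaling we derive a local Markov inequality for theta sums with an absolute constant, which remains valid during all excursions into the cusp of the modular surface.
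\end{abstract}

\tableofcontents

\section{Introduction}

Let $T$ be an ergodic transformation of a probability space and let $f$ be a complex function on that space. The ergodic sums of $f$ are the vertical displacements of the \emph{cylinder extension}
\[
(\omega,z)\mapsto (T\omega,\ z+f(\omega)),\qquad z\in\CC .
\]
If the cohomological equation $g\circ T-g=f$ has a solution, every orbit of the extension lies on a translate of the graph of $g$. At the opposite extreme the extension is ergodic, and the ergodic sums fill the plane. We refer to \cite{Sch77,Aa} for the general theory.

When the sums have size $\sqrt n$ the plane is the critical dimension, as it is for random walks, and even recurrence is a delicate question. In this article we decide it, together with ergodicity, for the basic cocycle over a Heisenberg nilflow.

\paragraph{Cylinder extensions and theta sums}
Set $\T=\R/\Z$ and $e(t)=\exp(2\pi i t)$. For $\theta\in\R$ consider the \emph{finite theta sums}
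\begin{equation}\label{eq:theta}
S_n(x)=\sum_{k=0}^{n-1}e(\theta k^2+kx),\qquad x\in\T,\quad n\ge0 .
\end{equation}
They are generated by the skew-shift $T$ of $\T^2$ and by its extension $F_\theta$ to $\T^2\times\CC$,
\[
T(x,y)=(x+2\theta,\ y+x+\theta),\qquad
F_\theta(x,y,z)=\big(T(x,y),\ z+e(y)\big).
\]
The map $F_\theta$ preserves the Lebesgue measure, and
\begin{equation}\label{eq:iterates}
F_\theta^n(x,y,z)=\big(x+2n\theta,\ y+nx+n^2\theta,\ z+e(y)S_n(x)\big).
\end{equation}

The size of the sums \eqref{eq:theta} has been known since Hardy and Littlewood \cite{HL} and Fiedler, Jurkat and K\"orner \cite{FJK}. The curves they trace in the plane were studied by Dekking and Mend\`es France \cite{DMF} and by Berry and Goldberg \cite{BG}, and the scaling limit of these curves by Cellarosi and Marklof \cite{CM}. These works do not tell whether the sums come back to a given bounded region.

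The question whether the sequence $(S_n(x))_{n\ge0}$ is dense in $\CC$ was taken up by Forrest \cite{Fo96,Fo00}. He proved density for almost every $x$ when the partial quotients of $\theta$ have summable reciprocals and $|\theta-p/q|<q^{-4-\varepsilon}$ has infinitely many solutions. Fayad \cite{Fa} proved that the extension is ergodic for a class of $\theta$ containing a residual set of positive Hausdorff dimension. Greschonig, Nerurkar and Voln\'y \cite{GNV} obtained ergodicity for a dense $G_\delta$ set of $\theta$, and showed that for irrational $\theta$ the cocycle is never a coboundary. Chen and Shparlinski \cite{CS} studied small values of Weyl sums of any degree in terms of Baire category and Hausdorff dimension.

All the density and ergodicity theorems just quoted rely on very good rational approximations. To our knowledge, neither ergodicity nor density for almost every $x$ was known for a set of $\theta$ of positive measure, or for a single $\theta$ of bounded type. We show that no arithmetic condition is needed.

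\begin{theorem}\label{thm:main}
For every irrational $\theta$, the map $F_\theta$ is conservative and ergodic.
\end{theorem}

\begin{corollary}\label{cor:dense}
Let $\theta$ be irrational. For almost every $x\in\T$ the sequence $(S_n(x))_{n\ge0}$ is dense in $\CC$. More precisely, for almost every $x$ and all continuous compactly supported functions $\varphi,\psi$ on $\CC$ with $\int\psi\ne0$,
\[
\lim_{N\to\infty}\frac{\sum_{n<N}\varphi(S_n(x))}{\sum_{n<N}\psi(S_n(x))}=\frac{\int_\CC\varphi}{\int_\CC\psi}\,.
\]
\end{corollary}

The hypothesis is optimal: if $\theta$ is rational, the sums are bounded for all but finitely many $x$.

The functions $\phi(x)e(y)$ correspond to one Schr\"odinger representation of the Heisenberg group. On them the cohomological equation has a single obstruction, the invariant distribution
\[
\mathcal D(\phi)=\sum_{j\in\Z}\widehat\phi(j)\,e(-j^2\theta).
\]
It turns out to be the only obstruction to ergodicity as well.

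\begin{corollary}\label{cor:dichotomy}
Let $\theta$ be irrational and let $f(x,y)=\phi(x)e(y)$, where $\sum_j|j|\,|\widehat\phi(j)|<\infty$. If $\mathcal D(\phi)=0$, then $f$ is a coboundary with continuous transfer function. Otherwise the cylinder extension of $T$ defined by $f$ is ergodic.
\end{corollary}

\paragraph{Renormalization and lower bounds}
Cosentino and Flaminio \cite{CF}, extending Flaminio and Forni \cite{FF}, regard an orbit segment on a Heisenberg nilmanifold as a current. They bring it to unit size by the renormalization flow and estimate a negative Sobolev norm of it by a height function on the moduli space. The passage from one scale to the next is controlled by boundary terms. The outcome is an upper bound for theta sums.

Our argument resembles this scheme but has a different aim. We compare \emph{two} Sobolev norms of the same renormalized segment and prove that they are equivalent, however large the height is. The renormalized segments therefore form a compact family, up to scalar factors, and this gives lower bounds.

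Let $q_0=1\le q_1<q_2<\cdots$ be the denominators of the convergents of $2\theta$. For $n\ge2$ let $q(n)$ be the largest of them which does not exceed $n/2$.

\begin{theorem}\label{thm:markov}
There are absolute constants $C,J\ge1$ with the following property. Let $\theta$ be irrational, $n\ge2$, $x\in\R$ and $0<r\le1$, and set $I=[x-r/n,\,x+r/n]$. Then
\begin{align}
\frac rn\,\max_I|S_n'|&\le C\max_I|S_n|,\label{eq:markov}\\
r^J\,|S_{q(n)}(x)|&\le C\max_I|S_n|.\label{eq:lower}
\end{align}
\end{theorem}

Thus on short intervals a theta sum behaves like a polynomial of bounded degree. The closest earlier result is due to Forni and Kanigowski \cite{FK}. They used the analyticity of renormalized ergodic integrals in the transverse directions, and normal families, to bound the measure of sublevel sets. Their estimates are uniform for frequencies of bounded type, but deteriorate in the cusp. Our application needs a constant that does not deteriorate, because we have no control on the scales at which the sums return.

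The second ingredient is recurrence. We prove it by a packing argument of the kind used by Conze \cite{Co}, Schmidt \cite{Sch98} and Chevallier and Conze \cite{CC}. For unbounded partial quotients this is a routine application of their method. For bounded partial quotients we use a reflection symmetry to make the curve retrace itself as many times as we wish. The use of the symmetries of this cocycle, in particular of its invariance under rotations, goes back to Forrest \cite{Fo00}.

Our arguments give no rate of return and no information on a prescribed value of $x$. They do not apply to Weyl sums of degree three or more.

\paragraph{Article organization}
Section~\ref{sec:background} collects the facts we need on theta sums and on cocycles. Section~\ref{sec:sobolev} is devoted to the Sobolev norms of renormalized segments and to Theorem~\ref{thm:markov}. Recurrence is established in Section~\ref{sec:recurrence}. In Section~\ref{sec:ergodicity} we combine the two to prove Theorem~\ref{thm:main} and its corollaries.

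\section{Heisenberg nilflows and theta sums}\label{sec:background}

\begin{notation}
From now on $\theta$ is irrational, and $p_i/q_i$ are the convergents of $2\theta$. Thus $|2q_i\theta-p_i|<1/q_{i+1}$ and $q_{i+2}\ge2q_i$. The Lebesgue measure of a set $A$ is written $|A|$. Unless a dependence is indicated, $c$ and $C$ are positive absolute constants, which may change from line to line. We set $\widehat\psi(t)=\int\psi(u)e(-tu)\,\D u$.
\end{notation}

\subsection{Orbit segments and renormalization}

\paragraph{The return map}
The skew-shift $T$ is the first return map of a nilflow on a three-dimensional Heisenberg nilmanifold to a transverse torus (see \cite{AFU}). It is ergodic, and the center of the group acts by translations in $y$. Concatenation of orbit segments gives
\begin{equation}\label{eq:cocycle}
S_{n+m}(x)=S_n(x)+e(\theta n^2+nx)\,S_m(x+2n\theta).
\end{equation}
Computing $S_{n+q}$ in two ways we obtain
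\begin{multline}\label{eq:stokes}
S_n(x)-e(\theta q^2+qx)\,S_n(x+2q\theta)\\
=S_q(x)-e(\theta n^2+nx)\,S_q(x+2n\theta).
\end{multline}
This is our form of Stokes' formula. The difference between a long segment and a translate of it consists of two short segments, one at each end.

\paragraph{Renormalization and height}
In the Schr\"odinger model, the orbit segment of length $n$, renormalized to unit length, is the measure $\sum_{k<n}e(\theta k^2+kx)\,\delta_{k/n}$ on $[0,1]$. We shall work with its Fourier transform $u\mapsto S_n(x+u/n)$.

The geometry of the renormalized nilmanifold is recorded by the point $2\theta+i/n^2$ of the modular surface. At the times $n=q_i$ this point lies in a fixed compact set. Between $q_i$ and $q_{i+1}$ it makes an excursion to height about $q_{i+1}/q_i$. We need the classical upper bound only at the times $q_i$.

\begin{proposition}[Hardy and Littlewood]\label{prop:HL}
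For all $x$ and all $n\le q_i$ we have $|S_n(x)|\le C\sqrt{q_i}$.
\end{proposition}

\begin{proof}
We recall the argument. Let $H(\alpha,t)$ be the supremum of the modulus of $\sum_{0\le k\le t'}e(\alpha k^2/2+k\xi)$ over $\xi\in\R$ and $0\le t'\le t$. This function is even and $1$-periodic in $\alpha$. The approximate functional equation of \cite{HL} (see also \cite{Mo}) gives, for $0<\alpha<1$,
\[
H(\alpha,t)\le\alpha^{-1/2}\big(H(1/\alpha,\alpha t)+C\big).
\]
Let $\alpha_0=\{2\theta\}$ and $\alpha_{j+1}=\{1/\alpha_j\}$. The product $\alpha_0\cdots\alpha_{j-1}$ lies between $1/(2q_j)$ and $1/q_j$. After $i$ iterations, a sum of length at most $q_i$ is therefore reduced to one term. Hence $H(\alpha_0,q_i)\le C\sum_{j\le i}\sqrt{q_j}\le C\sqrt{q_i}$.
\end{proof}

\subsection{Essential values}
Let $f(x,y)=e(y)$ and let $f_n$ be its ergodic sums, so that $f_n(x,y)=e(y)S_n(x)$ for $n\ge0$. A number $w\in\CC$ is an \emph{essential value} of $f$ if, for every $A\subset\T^2$ with $|A|>0$ and every $\varepsilon>0$, there is $n\in\Z$ such that $A\cap T^{-n}A\cap\{|f_n-w|<\varepsilon\}$ has positive measure. We use the following standard facts \cite[\S3 and \S5]{Sch77}.

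\begin{proposition}\label{prop:schmidt}
The set $E(f)$ of essential values is a closed subgroup of $\CC$, and $F_\theta$ is ergodic if and only if $E(f)=\CC$. If a compact set $K$ is disjoint from $E(f)$, there is $A\subset\T^2$ with $|A|>0$ such that $A\cap T^{-n}A\cap\{f_n\in K\}$ is a null set for every $n$.
\end{proposition}

\begin{lemma}\label{lem:rotation}
Either $E(f)=\{0\}$ or $E(f)=\CC$.
\end{lemma}

\begin{proof}
The translation $(x,y)\mapsto(x,y+t)$ preserves the measure, commutes with $T$ and multiplies $f$ by $e(t)$. Hence the group $E(f)$ is invariant under all rotations.
\end{proof}

\section{Sobolev norms of renormalized orbit segments}\label{sec:sobolev}

\subsection{Sobolev norms and compactness}
Let $\B$ be the space of finite sums $G(u)=\sum_jc_je(t_ju)$ with frequencies $t_j\in[-2,2]$. For an integer $s\ge0$ we set
\[
\|G\|_{-s}=\sup_{u\in\R}\,(1+|u|)^{-s}|G(u)| .
\]
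This is a norm of Sobolev type, of order $-s$, of the measure $\sum_jc_j\delta_{t_j}$. It is finite, and it decreases as $s$ increases.

For a Schwartz function $\psi$, the inequality $1+|u-v|\le(1+|u|)(1+|v|)$ gives
\begin{equation}\label{eq:conv}
\|G*\psi\|_{-s}\le C(\psi,s)\,\|G\|_{-s}.
\end{equation}
Fix $\chi$ such that $\widehat\chi$ is smooth, compactly supported and equal to $1$ on $[-2,2]$. Then $G=G*\chi$ for $G\in\B$, and we obtain Bernstein's inequality
\begin{equation}\label{eq:bernstein}
\|G^{(j)}\|_{-s}\le C(j,s)\,\|G\|_{-s}.
\end{equation}
In particular $\sup|S_n'|\le Cn\sup|S_n|$.

\begin{definition}
A non-zero $G\in\B$ is \emph{$(s,\Lambda)$-tight} if
\[
\|G\|_{-s}\le\Lambda\,\|G\|_{-s-1}.
\]
We also write $M_G(r)=\max_{|u|\le r}|G(u)|$.
\end{definition}

\begin{lemma}\label{lem:tight}
Given $s$ and $\Lambda$, there are an integer $J\ge1$ and a constant $C$, depending only on $s$ and $\Lambda$, such that every $(s,\Lambda)$-tight $G$ satisfies, for $0<r\le1$ and $\rho\ge r$,
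\begin{enumerate}
\item $\|G\|_{-s}\le C\max_{0\le j\le J}|G^{(j)}(0)|$;
\item $r^J\|G\|_{-s}\le C\,M_G(r)$;
\item $M_G(\rho)\le C(\rho/r)^JM_G(r)$;
\item $r\,M_{G'}(r)\le C\,M_G(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof constants depend on $s$ and $\Lambda$. Normalize $G$ so that $\|G\|_{-s}=1$. The formula $G(\zeta)=\int G(u)\chi(\zeta-u)\,\D u$ holds for all $\zeta\in\CC$. It shows that the normalized tight functions are uniformly bounded on compact subsets of $\CC$, so they form a normal family.

For $|u|>\Lambda$ we have $(1+|u|)^{-s-1}|G(u)|\le(1+\Lambda)^{-1}$, whereas $\|G\|_{-s-1}\ge\Lambda^{-1}$. Hence $M_G(\Lambda)\ge\Lambda^{-1}$, and no limit of the family vanishes identically. If (1) failed for all $J$ and $C$, some limit would have all its derivatives equal to zero at the origin. This proves (1). We may assume that $J\ge s$.

Let $P$ be the Taylor polynomial of $G$ of degree $J$ at the origin, and let
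\[
m(r)=\max_{0\le j\le J}|G^{(j)}(0)|\,r^j .
\]
By (1), $m(r)\ge cr^J$ for $r\le1$. All norms on polynomials of degree at most $J$ are equivalent, so that
\[
c\,m(r)\le M_P(r)\le C\,m(r),\qquad r\,M_{P'}(r)\le C\,m(r).
\]
By \eqref{eq:bernstein} and Taylor's formula, for $r\le1$,
\[
M_{G-P}(r)+r\,M_{G'-P'}(r)\le Cr^{J+1}\le Cr\,m(r).
\]
It follows that $M_G(r)+rM_{G'}(r)\le C\,m(r)$ for $r\le1$, and that $M_G(r)\ge c\,m(r)$ for $r$ at most some constant $r_0$. The latter inequality extends to $r_0\le r\le1$, because there $M_G(r)\ge M_G(r_0)$ and $m(r_0)\ge r_0^Jm(r)$.

This proves (2) and (4). It also proves (3) for $\rho\le1$, since $m(\rho)\le(\rho/r)^Jm(r)$. For $\rho>1$ we have $M_G(\rho)\le(1+\rho)^s\le C\rho^J$, and (3) follows from (2).
\end{proof}

\subsection{Returns to the compact part of the moduli space}

\begin{proposition}\label{prop:compact}
Let $q=q_i$, $x\in\R$ and $G(v)=S_q(x+v/q)$. Then
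\[
c\sqrt q\le\|G\|_{-1}\le\|G\|_0\le C\sqrt q .
\]
\end{proposition}

\begin{proof}
The upper bound is Proposition~\ref{prop:HL}. Write $p=p_i$ and $\theta=p/(2q)+\beta$, so that $|\beta|q^2\le1$. Choose $x^*=x+v^*/q$ in $p/2+\Z/q$ with $|v^*|\le1$, and consider the Gauss sum
\[
\Gamma=\sum_{k=0}^{q-1}e\Big(\frac{pk^2}{2q}+kx^*\Big).
\]
Its terms are $q$-periodic in $k$. Therefore
\[
|\Gamma|^2=\sum_{l\bmod q}e\Big(\frac{pl^2}{2q}+lx^*\Big)\sum_{k\bmod q}e\Big(\frac{pkl}{q}\Big)=q,
\]
because $p$ and $q$ are coprime.

Let $w(t)=e(-\beta q^2t^2+v^*t)\,\widehat\chi(t)$. Then
\[
\Gamma=\sum_{k=0}^{q-1}e(\theta k^2+kx)\,w(k/q)=\int_\R\widehat w(v)\,G(v)\,\D v .
\]
The function $w$ has fixed compact support and its first three derivatives are bounded by an absolute constant. Hence $|\widehat w(v)|\le C(1+|v|)^{-3}$, and $\sqrt q\le C\|G\|_{-1}$.
\end{proof}

Thus these functions are $(0,\Lambda_0)$-tight, with $\Lambda_0$ absolute. Let $J_0$ be the corresponding integer given by Lemma~\ref{lem:tight}.

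\begin{corollary}\label{cor:growth}
If $q=q_i\le n$, then for every $x$ the function $U(u)=S_q(x+u/n)$ satisfies $\|U\|_{-J_0}\le C\,M_U(1)$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:tight}(3) to the function $G$ of Proposition~\ref{prop:compact}, with $r=q/n$ and $\rho=r\max\{1,|u|\}$.
\end{proof}

\begin{corollary}\label{cor:BC}
For almost every $x$ we have $|S_{q_i}(x)|\to\infty$ as $i\to\infty$.
\end{corollary}

\begin{proof}
Let $q=q_i$ and $G(v)=q^{-1/2}S_q(v/q)$. By \eqref{eq:bernstein}, the derivatives of $G$ of order at most $J_0+1$ are bounded by $C$. By Lemma~\ref{lem:tight}(1), applied to the translates of $G$, at every point some derivative of order at most $J_0$ has modulus at least $c$. We may therefore cover $[0,q]$ by at most $Cq$ intervals of length at most $1$, on each of which $|\varphi^{(j)}|\ge c$ for some $j\le J_0$ and some $\varphi\in\{\operatorname{Re}G,\operatorname{Im}G\}$.

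By van der Corput's sublevel set estimate, for $\varepsilon\le1$ the set $\{|G|\le\varepsilon\}$ meets each of these intervals in measure at most $C\varepsilon^{1/J_0}$. (If $j=0$ the intersection is empty for small $\varepsilon$.) Taking $\varepsilon=q^{-1/4}$ we get
\[
\big|\{x\in\T:\ |S_q(x)|\le q^{1/4}\}\big|\le Cq^{-1/(4J_0)} .
\]
Since $q_i$ grows at least geometrically, the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Excursions into the cusp}
We now transfer tightness from the times $q_i$ to all times. The tool is \eqref{eq:stokes}, read as a difference equation for the long segment.

\begin{proposition}\label{prop:cusp}
Let $s=J_0+2$. For all $n\ge2$ and all $x$, the function $G(u)=S_n(x+u/n)$ satisfies
\[
\|G\|_{-s}\le C\,\|G\|_{-s-1},\qquad |S_{q(n)}(x)|\le C\,\|G\|_{-s}.
\]
\end{proposition}

\begin{proof}
Let $q=q(n)=q_i$, where $q_i\le n/2<q_{i+1}$, and set
\[
\lambda=q/n,\qquad h=n(2q\theta-p_i),\qquad a(u)=e(\theta q^2+qx+\lambda u).
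\]
Then $0<\lambda\le1/2$ and $0<|h|<2$. Formula \eqref{eq:stokes}, at the point $x+u/n$, becomes
\begin{equation}\label{eq:difference}
G(u)-a(u)\,G(u+h)=R(u),
\end{equation}
where $R=U-V$ and
\[
U(u)=S_q(x+u/n),\qquad V(u)=e(\theta n^2+nx+u)\,S_q(x+2n\theta+u/n).
\]
It will be convenient to write \eqref{eq:difference} also as
\begin{equation}\label{eq:difference2}
R(u)=(1-a(u))\,G(u)-a(u)\big(G(u+h)-G(u)\big).
\end{equation}
The size of the operator on the right is measured by
\[
\kappa(u)=\max\{|h|,\ |1-a(u)|,\ \lambda\}\le2 .
\]
Since $|a'|=2\pi\lambda$, we have
\begin{equation}\label{eq:kappa}
\kappa(u)\le7(1+|u|)\,\kappa(0),\qquad \kappa(0)\le7(1+|u|)\,\kappa(u).
\end{equation}

\smallskip\noindent
\emph{The boundary term.} By \eqref{eq:difference2}, \eqref{eq:bernstein} and \eqref{eq:kappa},
\[
\|R\|_{-s-2}\le C\,\kappa(0)\,\|G\|_{-s-1}.
\]
The frequencies of $U$ lie in $[0,1/2]$ and those of $V$ in $[1,3/2]$. Hence $U$ and $V$ are convolutions of $R$ with two fixed Schwartz functions, and \eqref{eq:conv} gives
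\[
M_U(1)+M_V(1)\le C\|R\|_{-s-2}.
\]
Corollary~\ref{cor:growth} applies to $U$, and also to $V$, whose modulus is $|S_q(x+2n\theta+u/n)|$. We conclude that
\begin{equation}\label{eq:UV}
\|U\|_{-J_0}+\|V\|_{-J_0}\le C\,\kappa(0)\,\|G\|_{-s-1}.
\end{equation}
As $U(0)=S_q(x)$, this proves the second inequality of the statement. Together with \eqref{eq:bernstein} it also yields, for all $u\in\R$,
\begin{equation}\label{eq:R}
|R(u)|+|R'(u)|\le C\,\kappa(0)\,(1+|u|)^{J_0}\,\|G\|_{-s-1}.
\end{equation}

\smallskip\noindent
\emph{Solution of the difference equation.} Let $0<\varepsilon<1$. We claim that, for all $u\in\R$ and with $C$ independent of $\varepsilon$,
\begin{equation}\label{eq:claim}
|G(u)|\le C(1+|u|)^{s}\big(\varepsilon^{-2}\|G\|_{-s-1}+\varepsilon\,\|G\|_{-s}\big).
\end{equation}
Fix $u$ and let $\sigma$ be the largest of the three numbers
\[
|h|,\qquad \varepsilon\,|1-a(u)|,\qquad \varepsilon^2\lambda .
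\]
Then $\sigma\ge\varepsilon^2\kappa(u)$. By \eqref{eq:kappa} and \eqref{eq:R}, for $|t|\le|u|$,
\begin{equation}\label{eq:Rsigma}
\frac{|R(t)|+|R'(t)|}{\sigma}\le C\varepsilon^{-2}(1+|u|)^{J_0+1}\|G\|_{-s-1}.
\end{equation}
Moreover, by \eqref{eq:bernstein},
\begin{equation}\label{eq:derivs}
\max_{|t-u|\le2}\big(|G'(t)|+|G''(t)|\big)\le C(1+|u|)^s\|G\|_{-s}.
\end{equation}

Suppose first that $\sigma=|h|$. Since $|a|=1$, equation \eqref{eq:difference} shows that $|G(t+h)|$ and $|G(t)|$ differ by at most $|R(t)|$. Starting from $u$ and moving towards the origin, we reach $[-2,2]$ in at most $|u|/|h|$ steps of length $|h|$, without leaving $[-|u|,|u|]$. Thus
\[
|G(u)|\le M_G(2)+|u|\,M_R(|u|)/\sigma .
\]
The claim follows from \eqref{eq:Rsigma}, because $s=J_0+2$.

Suppose next that $\sigma=\varepsilon|1-a(u)|$. Then $|h|\le\varepsilon|1-a(u)|$, and dividing \eqref{eq:difference2} by $1-a(u)$ we get
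\[
|G(u)|\le|R(u)|/\sigma+\varepsilon\max_{|t-u|\le2}|G'(t)| .
\]
The claim follows from \eqref{eq:Rsigma} and \eqref{eq:derivs}.

Suppose finally that $\sigma=\varepsilon^2\lambda$. Then $|1-a(u)|\le\varepsilon\lambda$ and $|h|\le\varepsilon^2\lambda$. Differentiating \eqref{eq:difference2} we find
\[
a'G=-R'+(1-a)G'-a'\big(G(\cdot+h)-G\big)-a\big(G'(\cdot+h)-G'\big).
\]
We evaluate at $u$ and divide by $|a'|=2\pi\lambda$. This gives
\[
|G(u)|\le|R'(u)|/\sigma+C\varepsilon\max_{|t-u|\le2}\big(|G'(t)|+|G''(t)|\big),
\]
and the claim follows as before.

By \eqref{eq:claim}, $\|G\|_{-s}\le C\varepsilon^{-2}\|G\|_{-s-1}+C\varepsilon\|G\|_{-s}$. Since $\|G\|_{-s}$ is finite, it suffices to choose $\varepsilon$ so that $C\varepsilon\le1/2$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:markov}}
By Proposition~\ref{prop:cusp}, the function $G(u)=S_n(x+u/n)$ is $(s,\Lambda)$-tight with $s$ and $\Lambda$ absolute. Inequality \eqref{eq:markov} is Lemma~\ref{lem:tight}(4). Inequality \eqref{eq:lower} follows from Lemma~\ref{lem:tight}(2) and the second estimate of Proposition~\ref{prop:cusp}.\qed

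\section{Recurrence}\label{sec:recurrence}

In this section we prove the first half of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:recurrence}
For every irrational $\theta$ the map $F_\theta$ is conservative.
\end{theorem}

\subsection{The packing inequality}

\begin{lemma}\label{lem:packing}
If $F_\theta$ is not conservative, there are a set $B\subset\T$ with $|B|>0$ and a constant $C_B$ such that, for all $x\in\T$ and $\rho\ge1$,
\begin{equation}\label{eq:packing}
\#\{k\ge0:\ x+2k\theta\in B,\ |S_k(x)|\le\rho\}\le C_B\,\rho^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be a wandering set of positive measure. For every compact set $\Omega\subset\T^2\times\CC$ we have $\sum_n|F_\theta^nW\cap\Omega|\le|\Omega|$. Hence almost every point of $W$ visits $\Omega$ only finitely many times. By \eqref{eq:iterates}, $|S_n(x)|\to\infty$ on a set of positive measure. We may thus find $n_0$ and a set $B$ of positive measure such that $|S_n|\ge1$ on $B$ for all $n\ge n_0$.

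If $x+2k\theta\in B$ and $k'\ge k+n_0$, then \eqref{eq:cocycle} gives $|S_{k'}(x)-S_k(x)|\ge1$. Therefore a set of diameter less than $1$ contains $S_k(x)$ for at most $n_0$ indices $k$ with $x+2k\theta\in B$. A disc of radius $\rho\ge1$ is covered by $C\rho^2$ such sets.
\end{proof}

We shall contradict \eqref{eq:packing} by exhibiting, at arbitrarily large scales, curves which spend too much time in a disc.

\subsection{Unbounded excursions}

\begin{lemma}\label{lem:unbounded}
There is an absolute constant $C_1\ge1$ with the following property. Let $m\ge1$ and $q=q_i$, and suppose that $q_{i+1}\ge m^3q_i$. Then there is a set of $x\in\T$ of measure $2/3$ on which $|S_k(x)|\le C_1\sqrt q$ for all $k\le mq$.
\end{lemma}

\begin{proof}
Let $p=p_i$ and $\varepsilon=q\,|2q\theta-p|\le m^{-3}$, and set $\zeta=e(qx+pq/2)$. Since $j^2\equiv j\pmod2$,
\[
e(\theta j^2q^2+jqx)=\zeta^j+O(j^2\varepsilon).
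\]
By Proposition~\ref{prop:HL} and Bernstein's inequality,
\[
S_q(x+2jq\theta)=S_q(x)+O(j\varepsilon\sqrt q).
\]
Hence \eqref{eq:cocycle} gives, for $l\le m$,
\[
S_{lq}(x)=S_q(x)\sum_{j<l}\zeta^j+O(m^3\varepsilon\sqrt q).
\]
The set where $|1-\zeta|\ge1$ has measure $2/3$, and on it the geometric sum has modulus at most $2$. So $|S_{lq}(x)|\le C\sqrt q$ on this set. For $lq\le k<(l+1)q$ we have $|S_k(x)-S_{lq}(x)|\le C\sqrt q$, by \eqref{eq:cocycle} and Proposition~\ref{prop:HL}.
\end{proof}

\subsection{Bounded excursions}
Suppose now that $q_{i+1}/q_i$ is bounded. Then there is a constant $C_\theta\ge1$ such that:
\begin{enumerate}
\item[(a)] $|S_n(x)|\le C_\theta\,n^{1/2}$ and $|S_n'(x)|\le C_\theta\,n^{3/2}$ for all $n$ and $x$;
\item[(b)] any $N$ consecutive terms of the sequence $(2k\theta)$ are $C_\theta/N$-dense and $1/(C_\theta N)$-separated in $\T$.
\end{enumerate}
Property (a) follows from Proposition~\ref{prop:HL} and Bernstein's inequality. Property (b) is the usual one of numbers of bounded type.

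\paragraph{The reflection}
Let $n$ be even and let $x=1/2-(n-1)\theta$. If $k+k'=n-1$, then $k'-k$ is odd and
\[
(\theta k'^2+k'x)-(\theta k^2+kx)=(k'-k)\big((n-1)\theta+x\big)\equiv\tfrac12\pmod1 .
\]
So the terms of indices $k$ and $k'$ in \eqref{eq:theta} are opposite. It follows that $S_n(x)=0$ and that
\begin{equation}\label{eq:reflection}
S_{n-k}(x)=S_k(x),\qquad 0\le k\le n .
\end{equation}
The second half of the curve retraces the first. We now iterate this, moving $x$ slightly each time.

\begin{lemma}\label{lem:doubling}
For every integer $\ell\ge0$ there are an integer $L\ge1$ and a number $\eta\in(0,1/C_\theta)$ with the following property. For every integer $N\ge1$ there are a point $x\in\T$ and a set $\mathcal K\subset[0,LN]$, which is a disjoint union of $2^\ell$ blocks of $N$ consecutive integers, such that
\[
|S_k(x')|\le(C_\theta+1-2^{-\ell-1})\sqrt N\qquad\text{for }k\in\mathcal K,\ \ |x'-x|\le\eta/N .
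\]
\end{lemma}

\begin{proof}
It suffices to find $L$, and then $x$ and $\mathcal K$, such that
\begin{equation}\label{eq:center}
|S_k(x)|\le(C_\theta+1-2^{-\ell})\sqrt N\qquad(k\in\mathcal K).
\end{equation}
Indeed, by (a), for $k\le LN$ and $|x'-x|\le\eta/N$ we have
\[
|S_k(x')-S_k(x)|\le C_\theta L^{3/2}\eta\sqrt N,
\]
and we choose $\eta$ so that $C_\theta L^{3/2}\eta\le2^{-\ell-1}$.

We argue by induction. For $\ell=0$, inequality \eqref{eq:center} holds with $L=1$, $\mathcal K=\{0,\dots,N-1\}$ and any $x$.

Assume the lemma for $\ell$, with data $L,\eta,x,\mathcal K$, and let $L_1=\lceil C_\theta/\eta\rceil$. By (b) there is an integer $j$ with $LN<j\le(L+L_1)N$ such that the point $x'=1/2-(2j-1)\theta$ is within $\eta/N$ of $x$. By \eqref{eq:reflection}, $S_{2j-k}(x')=S_k(x')$ for $k\in\mathcal K$. The set $2j-\mathcal K$ lies to the right of $LN$, hence it is disjoint from $\mathcal K$. Therefore \eqref{eq:center} holds at level $\ell+1$ for the point $x'$, the set $\mathcal K\cup(2j-\mathcal K)$ and the integer $2(L+L_1)$.
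\end{proof}

\paragraph{Proof of Theorem~\ref{thm:recurrence}}
Suppose that $F_\theta$ is not conservative, and let $B$ be given by Lemma~\ref{lem:packing}.

Assume first that $q_{i+1}/q_i$ is unbounded, and fix $m\ge1$. For infinitely many $q=q_i$, Lemma~\ref{lem:unbounded} and \eqref{eq:packing} give
\[
\frac1{mq}\sum_{k<mq}\mathbf 1_B(x+2k\theta)\le\frac{C_B\,C_1^2}{m}
\]
on a set of measure $2/3$. By the ergodic theorem the left side converges in measure to $|B|$. Hence $|B|\le C_BC_1^2/m$ for every $m$, a contradiction.

Assume now that $q_{i+1}/q_i$ is bounded, and fix $\ell\ge0$. Let $\eta$, and for each $N$ the data $x$ and $\mathcal K$, be as in Lemma~\ref{lem:doubling}. Set $I=[x,x+\eta/N]$. Integrating \eqref{eq:packing} over $I$ we obtain
\begin{equation}\label{eq:integrated}
\frac1{N|I|}\int_I\ \sum_{k\in\mathcal K}\mathbf 1_B(x'+2k\theta)\,\D x'\le C_B\,(C_\theta+1)^2 .
\end{equation}
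Choose a real continuous function $g$ on $\T$ with $\|\mathbf 1_B-g\|_{L^1}\le\eta|B|/8$. By (b), the intervals $I+2k\theta$ are disjoint when $k$ runs over one block of $\mathcal K$. Since $N|I|=\eta$, each block contributes to the left side of \eqref{eq:integrated} at least
\[
\min_{x'\in\T}\ \frac1N\sum_{k<N}g(x'+2k\theta)\ -\ \frac{\|\mathbf 1_B-g\|_{L^1}}{\eta}\,.
\]
The averages of $g$ converge uniformly to $\int g\ge7|B|/8$, so this quantity is at least $|B|/2$ for large $N$. Hence $2^{\ell-1}|B|\le C_B(C_\theta+1)^2$ for every $\ell$, again a contradiction.\qed

\section{Ergodicity}\label{sec:ergodicity}

\subsection{The essential values}
At a return time $n$ the sum $S_n$ is small at some point $x$. We move $x$ until $|S_n|$ reaches $1$. By Theorem~\ref{thm:markov} the displacement needed is $o(1/n)$, so both ends of the orbit segment hardly move. By the same theorem, $|S_n|$ is comparable to $1$ on a definite part of the way.

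We use the strong density theorem \cite[Ch.~IV, \S10]{Sa}: if $A\subset\R^2$ is measurable, then for almost every $\omega\in A$ the ratio $|A\cap Q|/|Q|$ tends to $1$ as $Q$ runs over the rectangles centered at $\omega$, with sides parallel to the axes and diameter tending to zero. The eccentricity of $Q$ is not restricted.

\paragraph{Proof of Theorem~\ref{thm:main}}
Conservativity is Theorem~\ref{thm:recurrence}. Suppose that $F_\theta$ is not ergodic. By Proposition~\ref{prop:schmidt} and Lemma~\ref{lem:rotation} we have $E(f)=\{0\}$. Hence there is $A\subset\T^2$ with $|A|>0$ such that, for all $n\ge1$,
\begin{equation}\label{eq:gap}
\big|A\cap T^{-n}A\cap\{(x,y):\ \tfrac12\le|S_n(x)|\le1\}\big|=0 .
\end{equation}
By Egorov's theorem and Corollary~\ref{cor:BC}, there is $A'\subset A$ of positive measure such that the convergence in the strong density theorem for $A$ is uniform on $A'$, and such that $|S_{q_i}(x)|\to\infty$ for all $(x,y)\in A'$.

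We apply conservativity to the set $A'\times\{|z|<1/2\}$. This gives a point $\omega=(x,y)\in A'$ and infinitely many $n$ with
\[
T^n\omega\in A',\qquad |S_n(x)|<1 .
\]
In what follows $n$ tends to infinity along these values.

For each fixed $r\in(0,1]$, inequality \eqref{eq:lower} shows that the maximum of $|S_n|$ on $[x-r/n,x+r/n]$ tends to infinity. So there are numbers $r_n>0$, tending to zero, such that
\[
\max_{I_n}|S_n|=1,\qquad\text{where }I_n=[x-r_n/n,\ x+r_n/n].
\]
By \eqref{eq:markov} we have $|S_n'|\le Cn/r_n$ on $I_n$. Hence $1/2\le|S_n|\le1$ on a subinterval of $I_n$ of length $r_n/(2Cn)=|I_n|/(4C)$.

Let $Q_n=I_n\times[y-r_n,y+r_n]$. By \eqref{eq:iterates}, the set $T^nQ_n$ is contained in the rectangle $Q_n'$ centered at $T^n\omega$ with sides $2r_n/n$ and $4r_n$. We have $|Q_n'|=2|Q_n|$. Both rectangles are centered at points of $A'$, and their diameters tend to zero. Therefore
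\[
|Q_n\setminus(A\cap T^{-n}A)|\le|Q_n\setminus A|+|Q_n'\setminus A|=o(|Q_n|).
\]
On the other hand, $1/2\le|S_n|\le1$ on a subset of $Q_n$ of measure at least $|Q_n|/(4C)$. For large $n$ this contradicts \eqref{eq:gap}.\qed

\begin{remark}
In \cite{Fa} the base is the double cover $(x,y)\mapsto(x+\theta,\,y+2x+\theta)$ of $T$, with the same cocycle $e(y)$, whose ergodic sums are $e(y)S_n(2x)$. That extension is ergodic too. It is a two-point extension of $F_\theta$, hence conservative, and the proof above applies with the horizontal sides of the rectangles halved.
\end{remark}

\subsection{Theta sums and smooth cocycles}

\paragraph{Proof of Corollary~\ref{cor:dense}}
By Theorem~\ref{thm:main} and Hopf's ratio ergodic theorem \cite[\S2.2]{Aa}, for given $\varphi$ and $\psi$ and almost every $(x,y,z)$ the stated limit holds with $S_n(x)$ replaced by $z+e(y)S_n(x)$. The continuous functions supported in a given disc form a separable space. Hence there is a set of full measure on which the limit holds for all pairs $(\varphi,\psi)$ at once.

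By Fubini's theorem, almost every $x$ is the first coordinate of a point $(x,y,z)$ of this set. Composing $\varphi$ and $\psi$ with the inverse of the isometry $w\mapsto z+e(y)w$ gives the statement for $S_n(x)$. Taking $\varphi=\psi\ge0$ supported in a small disc, or comparing two such functions, we see that every disc is visited.\qed

\paragraph{Proof of Corollary~\ref{cor:dichotomy}}
Let $f_0(x,y)=e(y)$. For every $j\in\Z$ we have
\[
e(jx+y)=e(-j^2\theta)\,f_0\circ T^j(x,y),\qquad f_0\circ T^j-f_0=g_j\circ T-g_j,
\]
where $g_j$ is the $j$-th ergodic sum of $f_0$, a continuous function bounded by $|j|$. The series $g=\sum_j\widehat\phi(j)e(-j^2\theta)g_j$ converges uniformly, and
\[
f=\mathcal D(\phi)\,f_0+g\circ T-g .
\]
If $\mathcal D(\phi)=0$, this is the first assertion. Otherwise the map
\[
(\omega,z)\mapsto\big(\omega,\ \mathcal D(\phi)z+g(\omega)\big)
\]
conjugates $F_\theta$ to the extension defined by $f$, and it multiplies the measure by a constant. The conclusion follows from Theorem~\ref{thm:main}.\qed

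\end{document}
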